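\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\title[Effective base point freeness in large characteristic]
{On the effective base point free theorem in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\MO}{\mathcal{O}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\up}[1]{\lceil #1\rceil}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Pic}{Pic}
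\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\begin{abstract}
We prove an effective base point free theorem for log smooth pairs of any dimension in large characteristic. In particular, let $L$ be a nef Cartier divisor of numerical dimension $\nu$ on a smooth projective $n$-fold $X$, with $aL-K_X$ ample for an integer $a\geq 1$. If the characteristic exceeds a constant depending only on $n$, then $|mL|$ is base point free for every $m\geq 2a+\nu(\nu+1)/2$. We also show that relatively numerically trivial Cartier divisors descend along $K_X$-negative contractions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(X,\Delta)$ be a projective klt pair and let $L$ be a nef Cartier divisor such that $aL-(K_X+\Delta)$ is ample. In characteristic zero, the theorem of Kawamata and Shokurov says that $|mL|$ is base point free for all large $m$. Koll\'ar \cite{Kol93} proved that a multiple depending only on $a$ and $\dim X$ is free. The proofs rest on Kodaira vanishing, which is false in positive characteristic.

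For threefolds in characteristic $p>5$, the divisor $L$ is semi-ample (see \cite{Kee99, Xu15, BW17}), but in characteristic two and three it may happen that only sufficiently divisible multiples are free \cite{Tan20}. Bernasconi \cite{Ber19} removed the divisibility for threefolds when $p$ is large and $L\not\equiv 0$, and pointed out that such a result is a prerequisite for Koll\'ar's theorem in positive characteristic. His theorem holds for $p>5$ by \cite{ABL22}. For large $p$, the case $L\equiv0$ follows from a recent vanishing theorem of Jiang \cite{Jia26}. These works use the Minimal Model Program for threefolds. In higher dimension there are partial results of Cascini, Tanaka and Xu \cite{CTX15}. Effective statements are delicate even for surfaces, where Fujita's conjecture fails \cite{GZZ22}; see \cite{Ros26} for a recent account.

The purpose of this article is to prove the base point free theorem for log smooth pairs of arbitrary dimension in large characteristic, with an explicit bound and with no divisibility condition.

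\begin{thm}[Theorem \ref{t-final}]\label{t-intro}
For all positive integers $n$ and $r$ there is a constant $p_0(n,r)$ with the following property. Let $k$ be a perfect field of characteristic $p>p_0(n,r)$. Let $(X,\Delta)$ be a projective log smooth klt pair of dimension $n$ over $k$ such that $r\Delta$ is integral. Let $L$ be a nef Cartier divisor of numerical dimension $\nu$ such that $aL-(K_X+\Delta)$ is ample for an integer $a\geq 1$. Then $|mL|$ is base point free for every integer
\[ m\geq \Bigl(1+\frac1r\Bigr)a+\frac{\nu(\nu+1)}{2}. \]
\end{thm}

The semi-ampleness of $L$ is part of the conclusion. We assume neither resolution of singularities nor the Minimal Model Program in positive characteristic. The pairs in the theorem do not form a bounded family and need not lift to characteristic zero.

\begin{remark}
Replacing $r$ by $ra$, we get freeness for all $m>a+\nu(\nu+1)/2$ when $p>p_0(n,ra)$. This is a bound of Angehrn--Siu type \cite{AS95, Kol97}. For adjoints of ample divisors on smooth complex varieties, linear bounds have recently been obtained in \cite{Han26, OAI26}.
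\end{remark}

On the way we obtain, in every dimension, the log smooth analogue of the descent theorem of \cite{Ber19}. The base is allowed to be a point.

\begin{thm}[Theorem \ref{t-descent}]\label{t-intro2}
Let $k$ and $(X,\Delta)$ be as in Theorem \ref{t-intro}. Let $f\colon X\to Z$ be a contraction onto a projective variety such that $-(K_X+\Delta)$ is $f$-ample. If $P$ is a Cartier divisor with $P\equiv_f0$, then $P\sim f^*P_Z$ for a Cartier divisor $P_Z$ on $Z$.
\end{thm}

\begin{cor}\label{c-intro}
Let $X$ be a smooth projective $n$-fold over an algebraically closed field of characteristic $p>p_0(n,1)$. Every $K_X$-negative extremal ray $\mathbb{R}_{\geq0}[C]$ has a contraction $f\colon X\to Z$ onto a projective variety, and the sequence
$0\to\Pic Z\to\Pic X\xrightarrow{\ \cdot C\ }\mathbb{Z}$ is exact.
\end{cor}

\begin{remark}
Our proof gives no explicit value for $p_0(n,r)$. We do not know whether it can be taken independent of $r$, or whether singular varieties can be allowed. In particular, Theorem \ref{t-intro} does not contain the threefold results quoted above.
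\end{remark}

\subsection{Sketch of the proof}
Statements in large characteristic are often proved by placing the varieties in a bounded family over $\mathbb{Z}$, as in \cite{CTW17}. This is impossible for $X$. We show instead that freeness at a point $x$ is governed by a bounded subscheme of $X$.

In Section \ref{s-equations} we embed $X$ by a divisor $M$, a controlled combination of $L$ and $-(K_X+\Delta)$, so that $X$ is a connected component of an intersection of quadrics. This step works in every positive characteristic.

In Section \ref{s-bounded} we consider the base scheme $B$ of the sections of $M$ vanishing to a large fixed order $J$ at $x$. It is the intersection of $X$ with a linear space of bounded dimension. Because of the quadrics, $B$ and its thickenings are bounded. As $p\to\infty$ they converge to a regular formal scheme of characteristic zero, where the ideal of $B$ can be principalised. The centres of the blow-ups are projective, so the same blow-ups can be performed on $X$. The log canonical threshold of $B$ is at most $n/J$. Hence a small multiple of $M$ produces a log canonical place $S$, which is a bounded variety. Sections on $S$ can be found in characteristic zero, and they lift to $X$ by the trace of Frobenius.

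In Section \ref{s-bpf} we use this construction twice. First we add a large multiple of $L$ to $M$. The degree bound on $B$ then forces $L|_B\equiv0$, which gives semi-ampleness and Theorem \ref{t-intro2}. Then we run the method of Angehrn and Siu on $S$ to get the explicit bound.

\section{Preliminaries}

\subsection{Notation}
\begin{enumerate}
\item We follow the terminology of \cite{KM98} and \cite{Laz04}. Theorems \ref{t-intro} and \ref{t-intro2} can be checked after base change, so from now on all ground fields are algebraically closed. Varieties are integral.
\item A pair $(X,\Delta)$ is \emph{log smooth klt} if $X$ is smooth and $\Delta$ is a $\Q$-divisor with simple normal crossing (snc) support and coefficients in $[0,1)$. We call it an \emph{$(n,r)$-pair} if moreover $X$ is projective of dimension $n$ and $r\Delta$ is integral.
\item A \emph{contraction} is a proper morphism $f\colon X\to Z$ with $f_*\MO_X=\MO_Z$.
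\item We write $P\preceq Q$ if $Q-P$ is nef.
\item We denote by $\varepsilon(M,x)$ the Seshadri constant of an ample Cartier divisor $M$ at a smooth point $x$ of a projective variety. If $\lambda<\varepsilon(M,x)$, then $|lM|$ separates $\lceil\lambda l\rceil$-jets at $x$ for all $l\gg0$ (see \cite[Theorem 5.1.17]{Laz04} and \cite[\S2]{MS14}).
\item In characteristic $p$, we denote by $F^e$ the iterated Frobenius and put $q=p^e$. For a Cartier divisor $D$ on a smooth variety $X$ we have the trace map
$\Tr^e\colon F^e_*\MO_X(K_X+q(D-K_X))\to\MO_X(D)$.
\end{enumerate}

\subsection{Admissible polarisations}

\begin{definition}
An ample Cartier divisor $H$ on an $(n,r)$-pair $(X,\Delta)$ is \emph{admissible} if $H-K_X$ is ample and $\pm\Sigma\preceq H$ for every reduced divisor $\Sigma\subset\Supp\Delta$.
\end{definition}

\begin{lem}\label{l-admissible}
Let $(X,\Delta)$ be an $(n,r)$-pair, $L$ a nef Cartier divisor and $a\geq1$ an integer such that $A=aL-(K_X+\Delta)$ is ample. Put $c_0=r(r(n+2)+2)$. Then $c_0(A+aL)+tL$ is admissible for every integer $t\geq0$.
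\end{lem}

\begin{proof}
The divisor $H=r(A+aL)$ is ample and Cartier, and $K_X+\Delta\preceq H$. We claim that $K_X+\Gamma+(n+1)H$ is nef whenever $0\leq\Gamma\leq\up{\Delta}$. By convexity we may assume that $\Gamma$ is reduced. Given a curve $C$, let $T$ be the smallest stratum of $(X,\Gamma)$ containing it. Then
\[ (K_X+\Gamma)\cdot C\geq K_T\cdot C\geq-(n+1)H\cdot C \]
by Mori's cone theorem on $T$ (\cite[Theorem 1.24]{KM98}).

Taking $\Gamma=\Delta\mp\Sigma/r$, we get $\pm\Sigma\preceq r(n+2)H$. Since $r\Delta$ is a sum of fewer than $r$ reduced divisors, it follows that $K_X\preceq(r(n+2)+1)H$. The lemma follows.
\end{proof}

\subsection{Limits as the characteristic goes to infinity}\label{ss-limits}
We use ultraproducts as in \cite{Sch10}. The generic limits of \cite{dFM09} are a related device.

Let $k_i$, $i\in\mathbb{N}$, be algebraically closed fields of characteristics $p_i\to\infty$. Fix a non-principal ultrafilter on $\mathbb{N}$. The ultraproduct $\KK$ of the $k_i$ is algebraically closed of characteristic zero. Statements about objects indexed by $i$ are understood to hold for \emph{almost all} $i$, that is, on a set in the ultrafilter. A \emph{constant} is a number independent of $i$. In particular, a bounded sequence of integers may be treated as a constant.

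A finite diagram of projective $\KK$-schemes and coherent sheaves has a model over a finitely generated subring $R\subset\KK$. The inclusion $R\subset\KK$ is induced by homomorphisms $R\to k_i$. By base change we get diagrams over the $k_i$, and we call the original diagram their \emph{limit}. We denote a limit by dropping the index.

A non-empty open subset of $\Spec R$ contains the image of $\Spec k_i$ for almost all $i$. Hence the usual results on spreading out (\cite[\S\S8--9]{EGA4}) give the following facts.
\begin{enumerate}
\item[(L1)] A constructible property, such as smoothness, ampleness, global generation or having snc support, holds for the limit if and only if it holds for almost all $i$.
\item[(L2)] Limits commute with fibre products, sums and products of ideals, reductions, irreducible and connected components, direct images and $\PP(-)$. They preserve intersection numbers and dimensions of cohomology groups.
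\item[(L3)] Closed subschemes of a fixed $\PP^l$ defined by forms of bounded degree have a limit. If $(Z_i,\mathcal{F}_i)$ has a limit, then so does every sequence of closed points of $Z_i$ or of global sections of $\mathcal{F}_i$. Consequently, if $Z_i\subset\PP^l$ has a limit and $\fa_i\subset\MO_{Z_i}$ are ideals with $\fa_i(c)$ globally generated for a constant $c$, then the $\fa_i$ have a limit.
\end{enumerate}

\subsection{Lifting sections}
The next statement combines the surjectivity theorem of Hara \cite{Har98} and Mehta--Srinivas \cite{MeS97} with the lifting of Frobenius stable sections \cite{Sch14}. Only $S_i$ is required to have a limit, not $Y_i$.

\begin{proposition}\label{p-lift}
Let $Y_i$ be a smooth projective variety over $k_i$, $S_i$ a prime divisor, and $\Xi_i$ a $\Q$-divisor not containing $S_i$, with $S_i+\Xi_i$ of snc support. Let $D_i$ be a Cartier divisor such that $N_i=D_i-(K_{Y_i}+S_i+\Xi_i)$ is ample. Suppose that $(S_i,\Xi_i|_{S_i},\MO_{S_i}(D_i))$ has a limit, the coefficients of $\Xi_i|_{S_i}$ being constants. Then the restriction map
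\[ H^0(Y_i,D_i+\up{-\Xi_i})\to H^0(S_i,(D_i+\up{-\Xi_i})|_{S_i}) \]
is surjective for almost all $i$.
\end{proposition}

\begin{proof}
Let $d=\dim S_i$, let $E_i=\Supp(\Xi_i|_{S_i})$ and let $A_i=N_i|_{S_i}$. Consider the groups
\[ H^v\bigl(S_i,\Omega^u_{S_i}(\log E_i)(-\up{lA_i})\bigr),\qquad u>0 .\]
By \cite[Proposition 3.6]{Har98} and Serre duality, the trace map
\[ H^0(S_i,K_{S_i}+\up{p_i^{e+1}A_i})\to H^0(S_i,K_{S_i}+\up{p_i^eA_i}) \]
is surjective if these groups vanish for $l=p_i^e$, $u+v=d-1$ and for $l=p_i^{e+1}$, $u+v=d$. For $l=1$ and $u+v<d$ they vanish by logarithmic Akizuki--Nakano vanishing on the limit (\cite[Corollary 3.8]{Har98}) and (L2). For $v<d$ and $l$ larger than a constant, they vanish by duality and relative Serre vanishing on a model. As $p_i\to\infty$, for almost all $i$ the trace map is surjective for every $e\geq0$.

Fix such an $i$ and drop the index. The trace map
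\[ F^e_*\MO_Y(K_Y+S+\up{qN})\to\MO_Y(K_Y+S+\up{N})=\MO_Y(D+\up{-\Xi}) \]
restricts to the trace map of $S$. For $e\gg0$ we have $H^1(Y,K_Y+\up{qN})=0$, so every section of $K_S+\up{qA}$ extends to $Y$. Taking traces, we conclude.
\end{proof}

\subsection{A freeness result in characteristic zero}
We need a version of the Angehrn--Siu argument which allows negative coefficients. Log canonical thresholds are then not semicontinuous in general, and hypothesis (1) below makes up for this.

\begin{proposition}\label{p-AS}
Let $g\colon S\to T$ be a surjective morphism of projective varieties over $\KK$, with $S$ smooth and $\dim T=d$. Let $\Theta$ be a $\Q$-divisor on $S$ with snc support, $z\in T$ a closed point, and $D$, $L$ Cartier divisors on $T$ with $L$ ample. Put $\mathcal{I}=g_*\MO_S(\up{-\Theta})$. Assume that
\begin{enumerate}
\item $\mathcal{I}\subset\MO_T$ inside the function field of $S$, and $\mathcal{I}_z=\MO_{T,z}$;
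\item $g^*(D-bL)-(K_S+\Theta)$ is ample for some $b\geq d(d+1)/2$.
\end{enumerate}
Then $\mathcal{I}(D)$ has a global section which does not vanish at $z$.
\end{proposition}

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. By (1), the pair $(S,\Theta)$ is sub-klt near $g^{-1}(z)$. Choose a rational $\delta>0$ such that $A=g^*(D-(b+\delta)L)-(K_S+\Theta)$ is ample.

\emph{Step 1. There is an effective $\Gamma_0\sim_\Q(d+\delta)L$ such that $(S,\Theta+g^*\Gamma_0)$ is not sub-klt near $g^{-1}(z)$.}

Take a smooth pointed curve $(C,0)$ and a morphism $\gamma\colon C\to T$ through a general point, with $\gamma(0)=z$. Since $((d+\delta)L)^d>d^d$, a count of conditions over the function field of $C$ gives a family $\Gamma\subset T\times C$ of effective $\Q$-divisors $\Gamma_t\sim_\Q(d+\delta)L$ with multiplicity greater than $d$ along the graph of $\gamma$. The pair $(S\times C,\Theta\times C+(g\times1)^*\Gamma)$ is then not sub-klt over the generic point of this graph.

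Add the divisor $S\times0$ to this pair and take a log resolution $W$. Write the crepant boundary as $\widetilde S+\Xi$, where $\widetilde S$ is the strict transform of $S\times0$. Let $h\colon W\to T\times C$ be the natural map. By (2), the divisor $-(K_W+\widetilde S+\Xi)$ is $h$-nef and $h$-big. Thus $R^1h_*\MO_W(\up{-\Xi}-\widetilde S)=0$ by Kawamata--Viehweg vanishing.

Suppose that $(S,\Theta+g^*\Gamma_0)$ is sub-klt near $g^{-1}(z)$. Then the function $1$ on $\widetilde S$ lifts to a section $u$ of $h_*\MO_W(\up{-\Xi})$ near $(z,0)$. This sheaf is contained in $\mathcal{I}\boxtimes\MO_C\subset\MO_{T\times C}$, so $u$ is a unit at $(z,0)$. Hence $\up{-\Xi}\geq0$ over a neighbourhood of $(z,0)$. This is a contradiction, because $(z,0)$ lies on the graph of $\gamma$.

\emph{Step 2.} Let $\mu\colon S'\to S$ be a log resolution of $(S,\Theta+g^*\Gamma_0)$. Put $g'=g\circ\mu$ and $K_{S'}+\Theta'=\mu^*(K_S+\Theta)$. By the usual tie breaking, there are a small effective $\Q$-divisor $E$ with $\mu^*A-E$ ample and a rational $c\in(0,1]$ such that
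\[ \Theta'+E+c\,g'^*\Gamma_0=S_1+\Xi' \]
has snc support and the following properties. The prime divisor $S_1$ is a component of $g'^*\Gamma_0$, it meets $g'^{-1}(z)$ and it does not occur in $\Xi'$. The coefficients of $\Xi'$ near $g'^{-1}(z)$ are less than one.

We have $\up{-\Xi'}\leq\up{-\Theta'}$. So $\mathcal{I}'=g'_*\MO_{S'}(\up{-\Xi'})$ is contained in $\mathcal{I}$, and it is trivial at $z$. The divisor
\[ g'^*(D-(b-d)L)-(K_{S'}+S_1+\Xi')\sim_\Q\mu^*A-E+(1-c)(d+\delta)g'^*L \]
is ample. Put $\Theta_1=\Xi'|_{S_1}$, $T_1=g'(S_1)\subsetneq T$ and $\mathcal{I}_1=g'_*\MO_{S_1}(\up{-\Theta_1})$. By Kawamata--Viehweg vanishing, both $\mathcal{I}'\to\mathcal{I}_1$ and $H^0(\mathcal{I}'(D))\to H^0(\mathcal{I}_1(D))$ are surjective. The first surjection shows that $S_1\to T_1$ satisfies (1), and (2) holds with $b-d$ in place of $b$. We conclude by induction and the second surjection.
\end{proof}

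\section{Effective embeddings and their equations}\label{s-equations}
In this section the characteristic $p>0$ is arbitrary. In Subsection \ref{ss-seshadri} we bound the Seshadri constants of a polarisation which dominates the canonical divisor. In Subsection \ref{ss-quadrics} we deduce that a bounded multiple embeds the variety with quadratic equations.

\subsection{Seshadri constants}\label{ss-seshadri}
As in \cite{CTX15}, we cut down base loci by Frobenius-linear maps. The induction passes through singular subvarieties, so we make the following definition.

\begin{definition}
Let $M$ be an ample Cartier divisor on a projective variety $W$, and let $t\geq1$ be a real number. A \emph{map of weight $t$} is a non-zero homomorphism $\varphi\colon F^e_*\MO_W(-sM)\to\MO_W$ with $e\geq1$ and $0\leq s\leq(q-1)t$. It \emph{generates at $x$} if $x$ is a smooth point and $\varphi$ locally generates $\mathcal{H}om(F^e_*\MO_W,\MO_W)$ over $F^e_*\MO_W$ at $x$.
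\end{definition}

Such a map generates at general points. Its iterates $\varphi^j$ have weight $t$ and generate wherever $\varphi$ does. On that locus, for ideals $\fa$ and $\fb$, we have $\varphi(F^e_*\fa)\subset\fb$ if and only if $\fa\subset\fb^{[q]}$ (\cite[Lemma 1.6]{Fed83}).

\begin{proposition}\label{p-seshadri}
There are numbers $1=C_0\leq C_1\leq\cdots$ with the following property. If $\dim W=d\geq1$ and a map $\varphi$ of weight $t$ generates at the closed point $x$, then $\varepsilon(M,x)\geq1/(C_dt)$.
\end{proposition}

\begin{proof}
We use induction on $d$. Put $C'=(d+1)C_{d-1}+2$ and $C''=2(d+2)C'$.

For $\lambda>0$, let $Z(\lambda)$ be the common zero set of all sections $s\in H^0(W,mM)$, $m\geq1$, with $\ord_xs\geq\lambda m$. This set grows with $\lambda$, and $Z(1/2)\neq W$ because $M^d\geq1$. If $x$ is an isolated point of $Z(\lambda)$, then $\varepsilon(M,x)\geq\lambda$.

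\begin{claim}
Let $\lambda\leq1/(2t)$ and let $V$ be a positive-dimensional irreducible component of $Z(\lambda)$ through $x$. Then $V\not\subset Z(\lambda/C'')$.
\end{claim}

By the claim, the dimension of $Z(\lambda)$ at $x$, if positive, drops when we divide $\lambda$ by $C''$. So the proposition holds with $C_d=2(C'')^d$. We now prove the claim.

Choose $m$ and a subspace $U\subset H^0(W,mM)$ of sections of order at least $\lambda m$ at $x$, with zero set $Z(\lambda)$. Let $(R,\fn)$ be the local ring of $W$ at the generic point of $V$. It is regular, and $\varphi$ generates there. The ideal generated by $U$ in $R$ contains some power $\fn^N$. Choose $l\geq 1$ such that $I_V(lM)$ is globally generated, and choose $Q=q^j>Nl$.

Take a product of $\kappa\geq0$ elements of $U$ which is not in $\fn^{[Q]}$, with $\kappa$ maximal. Multiply it by as many sections of $I_V(lM)$ as possible while staying outside $\fn^{[Q]}$. By the maximality of $\kappa$, fewer than $N$ such factors occur. The resulting section $h$ satisfies
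\[ h\notin\fn^{[Q]},\qquad \fn h\subset\fn^{[Q]},\qquad \ord_xh\geq\lambda\delta Q,\qquad\text{where }\delta=\kappa m/Q. \]
The map $\psi=\varphi^j(h\,\cdot)$ has weight $t'=2(t+\delta)$. By the first two properties, it induces a non-zero map $\psi_V$ on $V$ of the same weight.

Let $y\in V$ be general and put $m'=\lfloor C't'\rfloor$. By induction,
\[ (m'-t')\,\varepsilon(M|_V,y)\geq d+1>\dim V+1. \]
The iterate $\psi^u$ maps $H^0(W,m_uM)$ to $H^0(W,m'M)$ for some integer $m_u\geq Q^u(m'-t')$. On $V$ we have $\fm_y^{(\dim V+1)Q^u}\subset(\fm_y^2)^{[Q^u]}$. Hence, for $u\gg0$, both maps
\[ H^0(W,m_uM)\to H^0(V,m_uM)\to\MO_V/(\fm_y^2)^{[Q^u]} \]
are surjective. As $\psi_V^u$ is surjective at $y$, the image of $\psi^u$ in $H^0(W,m'M)$ surjects onto $\MO_V/\fm_y^2$. In particular, it contains two sections which are linearly independent on $V$. Therefore it contains a section $\sigma$ which vanishes at $x$ but not on $V$.

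At $x$, the section $\sigma$ lies in $\varphi^j(F^{je}_*h\MO_W)$. We have $\fm_x^{(v+d-1)Q}\subset(\fm_x^v)^{[Q]}$ for all $v\geq1$, so $\ord_x\sigma\geq\lambda\delta-d$. Using $\lambda t\leq1$, we obtain
\[ \ord_x\sigma\geq\max\{1,\lambda\delta-d\}\geq\frac{1+\lambda\delta}{d+2}\geq\frac{\lambda(t+\delta)}{d+2}\geq\frac{\lambda m'}{C''}. \]
This proves the claim.
\end{proof}

\subsection{Quadratic equations}\label{ss-quadrics}
In the next proof, Serre vanishing on a Frobenius cover takes the place of Kodaira vanishing, as in \cite{Klr08}.

\begin{proposition}\label{p-quadrics}
For every $n$ there is an integer $c_n\geq 1$ with the following property. Let $X$ be a smooth projective $n$-fold and $H$ an ample Cartier divisor with $H-K_X$ ample. Put $M=c_nH$. Then
\begin{enumerate}
\item $M+N$ is very ample for every nef Cartier divisor $N$;
\item in the embedding given by $|M|$, the variety $X$ is an open and closed subscheme of the intersection of the quadrics containing it.
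\end{enumerate}
\end{proposition}

\begin{proof}
By duality, a section of $(q-1)(H-K_X)$ which does not vanish at $x$ is a map of weight one which generates at $x$. So $\varepsilon(H,x)\geq1/C_n$ for all $x$. By \cite[Theorem 3.1]{MS14}, the divisor $K_X+P$ is very ample if $P$ is ample and $\varepsilon(P,x)>2n$ for all $x$. Put $H_1=\up{2nC_n+2}H$. Then $H_1+N$ is very ample for all nef $N$. Let $d=n+2$ and $M=dH_1$. This gives (1).

For (2), fix a closed point $y$ and $s\in H^0(X,\fm_y^2(M))$. Consider the truncated Koszul complexes which end in the surjections
\[ H^0(\fm_y(H_1))\otimes\MO_X(-H_1)\to\fm_y,\qquad H^0(H_1)\otimes\MO_X(-H_1)\to\MO_X. \]
The tensor product of two copies of the first and $d-1$ copies of the second is a complex $\mathcal{C}_\bullet\to\fm_y^2$. Its last map is surjective, and it is exact away from $y$. The term $\mathcal{C}_j$ is a sum of copies of $\MO_X(-(d+1+j)H_1)$.

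Pull this complex back by the flat morphism $F^e$ and twist by $K_X+q(2M-K_X)$. The $j$-th term becomes a sum of copies of
\[ \MO_X\bigl(K_X+q((d-1-j)H_1-K_X)\bigr). \]
For $j\leq n$ the divisor $(d-1-j)H_1-K_X$ is ample. So for $e\gg0$, the $j$-th cohomology of the $j$-th term vanishes for all $j\geq1$. Since the homology of the complex has finite support, its last map is surjective on global sections.

We have $\varepsilon(M-K_X,y)\geq d-1>n$. For $e\gg0$, the sections of $K_X+q(M-K_X)$ therefore surject onto $\MO_X/\fm_y^{[q]}$. Choose one of them, $u$, with $\Tr^e(u)(y)\neq0$. By the previous paragraph we can write
\[ s^qu=\sum(v\,v'\,h_1\cdots h_{d-1})^q\,w, \]
where $v,v'\in H^0(\fm_y(H_1))$, $h_l\in H^0(H_1)$ and $w\in H^0(K_X+q((d-1)H_1-K_X))$. Taking traces gives
\[ s\cdot\Tr^e(u)=\sum(v\,h_1\cdots h_{d-1})\cdot(v'\Tr^e(w)). \]
This is a quadratic relation between sections of $M$, and both factors of each term on the right vanish at $y$. So it defines a quadric containing $X$ whose differential at $y$ is a non-zero multiple of the linear form $s$.

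The forms $s$ cut out the embedded tangent space of $X$ at $y$. Hence the intersection of all quadrics containing $X$ has an $n$-dimensional tangent space at $y$, and so it coincides with $X$ near $y$.
\end{proof}

\section{Bounded neighbourhoods of a point}\label{s-bounded}
In this section we construct the bounded variety from which sections are lifted (Proposition \ref{p-main}). We keep the conventions of Subsection \ref{ss-limits} and fix the following data.
\begin{itemize}
\item Positive integers $n$, $r$, $J$. We put $\epsilon=4n/J$.
\item For each $i$, an $(n,r)$-pair $(X_i,\Delta_i)$ over $k_i$, a closed point $x_i$, and an admissible divisor $H_i$. We embed $X_i$ by $M_i=c_nH_i$.
\item The base ideal $\fb_i\subset\fm_{x_i}^J$ of the subspace $H^0(\fm_{x_i}^J(M_i))\subset H^0(M_i)$, and the subscheme $B_i$ which it defines.
\end{itemize}
Thus $B_i=X_i\cap\Lambda_i$ for a linear space $\Lambda_i$ of dimension less than $J^n$. We call a sequence of Cartier divisors $D_i$ \emph{bounded} if $\pm D_i\preceq cM_i$ for a constant $c$.

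\subsection{Thickenings of the base scheme}

\begin{lem}\label{l-thick}
The following hold.
\begin{enumerate}
\item Every irreducible component of $B_i$, with its reduced structure, has degree less than $2^{J^n}$.
\item For each $l\geq1$, the schemes $V(\fb_i^l)$, embedded in their linear spans, have a limit.
\item The number of components of $\Delta_i$ which meet $B_i$ is bounded, and their restrictions to $V(\fb_i^l)$ have limits.
\end{enumerate}
\end{lem}

\begin{proof}
By Proposition \ref{p-quadrics}, a section of $X_i$ by a linear space of bounded dimension is a union of connected components of an intersection of quadrics in that space. So such sections have a limit. This applies to $B_i$, and (1) follows from B\'ezout's theorem.

For (2), it is enough to bound the dimension of the linear span of $V(\fb_i^l)$. Indeed, $V(\fb_i^l)$ is defined in the corresponding linear section by the $l$-th power of the ideal of $B_i$.

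Let $I_i=\sqrt{\fb_i}$. As $B_i$ has a limit, $I_i^h\subset\fb_i$ for a constant $h$. Put $u=nhl$. By \cite[Theorem 1.1]{HH02}, the symbolic power $I_i^{(u)}$ is contained in $I_i^{hl}\subset\fb_i^l$. So a section of $M_i$ which vanishes to order $u$ at all closed points of $B_i$ vanishes on $V(\fb_i^l)$. The bundle of principal parts of $M_i$ of order $u-1$ is filtered by the bundles $\Sym^j\Omega_{X_i}(M_i)$ with $j<u$. It therefore suffices to bound the number of sections of these bundles on each reduced component $V_i$ of $B_i$.

The bundle $\Omega_{X_i}(2M_i)$ is globally generated, and so is $2M_i-K_{X_i}$ by Proposition \ref{p-quadrics}(1). Hence $T_{X_i}(2nM_i)=\Omega^{n-1}_{X_i}(2nM_i-K_{X_i})$ is globally generated. Dually, $\Omega_{X_i}$ is a subbundle of a sum of copies of $\MO_{X_i}(2nM_i)$. After projecting to suitable summands, $\Sym^j\Omega_{X_i}(M_i)|_{V_i}$ embeds in $\binom{n+j-1}{j}$ copies of $\MO_{V_i}(2nj+1)$. As $V_i$ has a limit, this gives the required bound.

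For (3), at most $n$ components of $\Delta_i$ contain $V_i$. Let $\Sigma_i$ be the sum of the others. If $d=\dim V_i\geq1$, then $\Sigma_i\cdot M_i^{d-1}\cdot V_i\leq\deg V_i$. This bounds the number of components which meet $V_i$. For every component $D$ of $\Delta_i$, the sheaf $\MO_{X_i}(2M_i-D)$ is globally generated, so we conclude by (L3).
\end{proof}

\subsection{Resolving the base ideal}

\begin{lem}\label{l-resolution}
Assume that $\fb_i\neq0$. There are projective log resolutions $\pi_i\colon Y_i\to X_i$ of $(X_i,\Delta_i,\fb_i)$, isomorphic over $X_i\setminus B_i$, with the following property. Write
\[ \fb_i\MO_{Y_i}=\MO_{Y_i}(-G_i),\qquad K_{Y_i}+\Delta_{Y_i}=\pi_i^*(K_{X_i}+\Delta_i). \]
The components of $G_i$ and $\Delta_{Y_i}$ which meet $G_i$ are constant in number and have constant coefficients. The morphisms $G_i\to B_i$ have a limit, and so do the restrictions to $G_i$ of these components and of their line bundles.
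\end{lem}

\begin{proof}
By Lemma \ref{l-thick} and \cite[\S10.6]{EGA1}, the limits of the $V(\fb_i^l)$ are the subschemes $V(\fb^l)$ of a Noetherian formal scheme $\mathfrak{X}$ over $\KK$ with ideal of definition $\fb$. The rings of its affine open subsets are quotients of power series rings over polynomial rings over $\KK$, so they are excellent \cite{Val75}.

A closed point $y$ of $\mathfrak{X}$ is a limit of points $y_i$, and $\MO_{\mathfrak X}/\fm_y^l$ is the limit of $\MO_{X_i}/\fm_{y_i}^l$ for each $l$. Hence $\mathfrak{X}$ is regular of dimension $n$. For the same reason, the components of $\Delta_i$ which meet $B_i$ give an snc divisor on $\mathfrak{X}$.

We use functorial principalisation for regular excellent schemes of characteristic zero (\cite[Theorems 1.1.11 and 1.1.13]{Tem18}). Applied to the spectra of the rings above, it glues to a sequence of blow-ups $\mathfrak{Y}\to\mathfrak{X}$ whose centres are regular subschemes of the inverse images of the scheme $V(\fb)$. On $\mathfrak{Y}$, the ideal $\fb$ defines a divisor whose union with the total transform of the boundary has snc support.

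We transfer the blow-ups one at a time. Suppose that we have constructed $Y_i'\to X_i$ and $\mathfrak{Y}'\to\mathfrak{X}$ such that $V(\fb^l\MO_{\mathfrak{Y}'})$ is the limit of $V(\fb_i^l\MO_{Y'_i})$ for each $l$. The next centre $Z$ is a smooth closed subscheme of the projective scheme $V(\fb\MO_{\mathfrak{Y}'})$. So it is the limit of smooth subschemes $Z_i\subset Y_i'$, which we blow up. As $Z$ is regularly embedded, its blow-up is $\PP(I_Z)$, and the part over $V(\fb^l)$ is $\PP(I_Z/\fb^lI_Z)$. Since $\fb^{l+1}\MO_{\mathfrak{Y}'}\subset\fb^lI_Z$, this is determined by $Z\subset V(\fb^{l+1}\MO_{\mathfrak{Y}'})$. The same holds on $Y'_i$. By (L2), the thickenings and the exceptional divisors of the blow-ups correspond again.

At the end we obtain $\pi_i\colon Y_i\to X_i$. The components of $V(\fb\MO_{\mathfrak Y})$ are limits of smooth prime divisors on $Y_i$. Consider the orders along these divisors of $\fb$, of the exceptional divisors and of the boundary components. These orders, the invertibility of $\fb\MO_{\mathfrak{Y}}$ and the snc condition are detected modulo a fixed power of $\fb$, by Nakayama's lemma. So they carry over to $Y_i$ along $\pi_i^{-1}(B_i)$. Elsewhere $\pi_i$ is an isomorphism. Finally, $K_{Y_i/X_i}$ is the sum of the total transforms of the exceptional divisors, with coefficients given by the codimensions of the centres minus one. So its coefficients are constants too.
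\end{proof}

\subsection{A bounded log canonical place}

\begin{proposition}\label{p-main}
Let $F_i\subset B_i$ be closed subsets which contain $x_i$ and have a limit $F$. There are smooth projective varieties $S_i$, $\Q$-divisors $\Theta_i$ with snc support and constant coefficients, and morphisms $\pi_i\colon S_i\to B_i$, having a limit $(S,\Theta,\pi)$, such that the following hold.
\begin{enumerate}
\item The set $\pi^{-1}(F)$ is not empty, and the components of $\Theta$ which meet it have coefficient less than one.
\item For every bounded sequence $D_i$, the line bundles $\pi_i^*\MO_{X_i}(D_i)$ have a limit $\MO_S(D)$.
\item Suppose moreover that $D_i-(K_{X_i}+\Delta_i)-\epsilon M_i$ is nef. Then $D-(K_S+\Theta)$ is ample. Every element of $H^0(S_i,\pi_i^*D_i+\up{-\Theta_i})$, seen as a rational section of $\pi_i^*D_i$, is the pull-back of an element of $H^0(X_i,D_i)$.
\end{enumerate}
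\end{proposition}

\begin{proof}
Assertion (2) holds for any sequence of morphisms $S_i\to B_i$ from smooth varieties which has a limit. Indeed, if $\pm D_i\preceq cM_i$ with $c$ an integer, then $(c+1)M_i\pm D_i$ are very ample. Choose $\Gamma_i\in|(c+1)M_i+D_i|$ not containing $\pi_i(S_i)$. Its ideal becomes globally generated after twisting by $(2c+2)M_i$. So $\pi_i^*\Gamma_i$ has a limit by (L3).

If $\fb_i=0$, then $B_i=X_i$, and we take $(S_i,\Theta_i)=(X_i,\Delta_i)$. Otherwise, take $Y_i$ as in Lemma \ref{l-resolution}. The divisor $\pi_i^*M_i-G_i$ is globally generated. Consider $\Q$-divisors $E_i$ supported on $G_i$, with constant coefficients, such that
\[ -\tfrac12G_i\leq E_i\leq\tfrac12G_i\quad\text{and}\quad(\pi_i^*M_i-2E_i)|_{G_i}\text{ is ample}. \]
The possible coefficient vectors include all rational points of a non-empty open set. To see this, take a small multiple of a relatively anti-ample exceptional divisor on the limit, and perturb it.

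For such $E_i$, the divisor
\[ \pi_i^*M_i-2E_i=(\pi_i^*M_i-G_i)+(G_i-2E_i) \]
is non-negative on curves outside $G_i$ and ample on $G_i$. It is therefore nef and $\pi_i$-ample. Adding $\pi_i^*M_i$, we see that $\pi_i^*M_i-E_i$ is ample. Put $G'_i=G_i+E_i\geq\frac12G_i$. Then $2\pi_i^*M_i-G_i'$ is ample on $Y_i$.

Let $c>0$ be the largest number such that $\Delta_{Y_i}+cG_i'$ has coefficients at most one near $\pi_i^{-1}(F_i)$. It is a rational constant. For a general choice of the coefficients of $E_i$, exactly one component $S_i$ meeting $\pi_i^{-1}(F_i)$ has coefficient one, and it is a component of $G_i$. Write
\[ \Delta_{Y_i}+cG_i'=S_i+\Xi_i,\qquad\Theta_i=\Xi_i|_{S_i}. \]
These data have a limit, and (1) holds. The triple $(X_i,\Delta_i,\fb_i^{c/2})$ is log canonical at $x_i$, and $\fb_i\subset\fm_{x_i}^J$. So $cJ/2\leq n$, that is, $2c\leq\epsilon$.

Now let $D_i$ be as in (3). Then
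\[ \pi_i^*D_i-(K_{Y_i}+S_i+\Xi_i)=\pi_i^*(D_i-K_{X_i}-\Delta_i-2cM_i)+c(2\pi_i^*M_i-G_i') \]
is ample. Restricting to $S_i$ and using (L1), we see that $D-(K_S+\Theta)$ is ample. By Proposition \ref{p-lift}, every section of $\pi_i^*D_i+\up{-\Theta_i}$ on $S_i$ extends to a section of $\pi_i^*D_i+\up{-\Xi_i}$ on $Y_i$. The components of $\Xi_i$ with negative coefficient are $\pi_i$-exceptional, so this extension comes from $H^0(X_i,D_i)$.
\end{proof}

\section{The effective base point free theorem}\label{s-bpf}
In Subsection \ref{ss-first} we prove freeness with a uniform but inexplicit bound, and we deduce the descent theorem. In Subsection \ref{ss-second} we use the resulting contraction to obtain the explicit bound.

\subsection{Semi-ampleness and descent}\label{ss-first}

\begin{thm}\label{t-uniform}
There are integers $p_1(n,r)$ and $t=t(n,r)$ with the following property. Let $(X,\Delta)$ be an $(n,r)$-pair in characteristic $p>p_1(n,r)$. Let $L$ be a nef Cartier divisor such that $A=aL-(K_X+\Delta)$ is ample for an integer $a\geq1$. Let $P$ be a Cartier divisor such that
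\begin{enumerate}
\item $\pm2P\preceq A$;
\item $P\cdot C=0$ for every curve $C$ with $L\cdot C=0$.
\end{enumerate}
Then $|mL+P|$ is base point free for all $m\geq2a+t$.
\end{thm}

\begin{proof}
Choose $J$ so that $\epsilon=4n/J$ satisfies $\epsilon c_nc_0\leq1/2$, and put $t=2^{J^n}$. It is enough to treat the range $2a+t\leq m<2(2a+t)$, because the case $P=0$ then allows us to add multiples of $(2a+t)L$.

Suppose that no $p_1$ exists. Then there is a sequence of counterexamples in characteristics $p_i\to\infty$, with base points $x_i$ of $D_i=m_iL_i+P_i$. We apply Section \ref{s-bounded} to
\[ H_i=c_0(A_i+a_iL_i)+tL_i, \]
which is admissible by Lemma \ref{l-admissible}. We have $\pm D_i\preceq5M_i$ and $\epsilon M_i\preceq\frac12(A_i+a_iL_i)+tL_i$. Hence
\[ D_i-(K_{X_i}+\Delta_i)-\epsilon M_i\succeq\bigl(m_i-\tfrac32a_i-t\bigr)L_i+\bigl(\tfrac12A_i+P_i\bigr)\succeq0. \]

Let $V$ be a $d$-dimensional component of $B_i$. If $L_i|_V\not\equiv0$, then
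\[ M_i^d\cdot V\geq t\,L_i\cdot\bigl(c_0(A_i+a_iL_i)\bigr)^{d-1}\cdot V\geq t, \]
which contradicts Lemma \ref{l-thick}(1). So $L_i$ is numerically trivial on $B_i$, and by (2) so is $D_i$.

Let $F_i$ be the connected component of $B_i$ containing $x_i$, and apply Proposition \ref{p-main}. The variety $S$ maps into $F$, so $\up{-\Theta}\geq0$. Moreover $D\equiv0$ and $D-(K_S+\Theta)$ is ample. By Kawamata--Viehweg vanishing over $\KK$,
\[ h^0(S,D+\up{-\Theta})=\chi(S,D+\up{-\Theta})=\chi(S,\up{-\Theta})=h^0(S,\up{-\Theta})>0. \]
By (L2) and Proposition \ref{p-main}(3), some section of $D_i$ does not vanish identically on $F_i$. Since $F_i$ is connected and $D_i|_{F_i}\equiv0$, this section vanishes nowhere on $F_i$. This contradicts the choice of $x_i$.
\end{proof}

\begin{thm}\label{t-descent}
Let $(X,\Delta)$ be an $(n,r)$-pair in characteristic $p>p_1(n,r)$. Let $f\colon X\to Z$ be a contraction onto a projective variety such that $-(K_X+\Delta)$ is $f$-ample. Then every Cartier divisor $P\equiv_f0$ is linearly equivalent to the pull-back of a Cartier divisor on $Z$.
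\end{thm}

\begin{proof}
Let $L$ be the pull-back of an ample Cartier divisor on $Z$. For $a\gg0$, the divisors $aL-(K_X+\Delta)\pm2P$ are ample. As $p_1$ does not depend on $a$, Theorem \ref{t-uniform} shows that $mL+P$ is free for some $m$. The associated morphism contracts the fibres of $f$, so it factors through $f$. Thus $mL+P$ is a pull-back from $Z$, and so is $P$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-intro}]
We shall take $p_0\geq p_1$. By Mori's cone theorem, the ray is cut out by a nef Cartier divisor $L$, and $aL-K_X$ is ample for $a\gg0$. Theorem \ref{t-uniform} gives the contraction, and Theorem \ref{t-descent} gives the exact sequence.
\end{proof}

\subsection{The explicit bound}\label{ss-second}

\begin{thm}\label{t-final}
There is a constant $p_0(n,r)\geq p_1(n,r)$ with the following property. Let $(X,\Delta)$ be an $(n,r)$-pair in characteristic $p>p_0(n,r)$. Let $L$ be a nef Cartier divisor of numerical dimension $\nu$ such that $A=aL-(K_X+\Delta)$ is ample for an integer $a\geq1$. Then $|mL|$ is base point free for all $m\geq(1+1/r)a+\nu(\nu+1)/2$.
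\end{thm}

\begin{proof}
Suppose that there is a sequence of counterexamples in characteristics $p_i\to\infty$, with base points $x_i$ of $m_iL_i$. We may assume that $\nu$ is constant, and we put $b=\nu(\nu+1)/2$. Let $l_i=2a_i+t$. By Theorem \ref{t-uniform}, we have $m_i<l_i$, and both $l_iL_i$ and $(l_i+1)L_i$ are free. So $L_i$ is the pull-back of an ample Cartier divisor under a contraction $f_i\colon X_i\to Z_i$ with $\dim Z_i=\nu$.

This time we apply Section \ref{s-bounded} to $H_i=c_0(A_i+a_iL_i)$, with $J$ so large that $\epsilon c_nc_0\leq1/r$. We have $l_iL_i\preceq(t+2)M_i$. For every constant integer $j\geq-b$, the sequence $(m_i+j)L_i$ is bounded, and
\[ (m_i+j)L_i-(K_{X_i}+\Delta_i)-\epsilon M_i\succeq\Bigl(m_i-b-a_i-\frac{a_i}r\Bigr)L_i+\Bigl(1-\frac1r\Bigr)A_i\succeq0. \]
So all these sequences satisfy the hypothesis of Proposition \ref{p-main}(3).

Let $\Phi_i$ be the fibre through $x_i$ of the morphism given by $|l_iL_i|$. Its ideal becomes globally generated after twisting by $(t+3)M_i$. Hence $B_i\cap\Phi_i$ has a limit. Let $F_i$ be its connected component through $x_i$. Then $f_i(F_i)=f_i(x_i)$. Take $(S,\Theta,\pi)$ as in Proposition \ref{p-main}.

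The limit of $\pi_i^*L_i$ is semi-ample. Indeed, if $l_i$ is constant, this follows from (L1). Otherwise $\pi_i^*L_i\equiv0$, because $l_iL_i$ is bounded; as two consecutive multiples are free, $\pi_i^*L_i$ is then trivial. Let $g\colon S\to T$ be the associated contraction. It is the limit of contractions $g_i\colon S_i\to T_i$, which are the Stein factorisations of $S_i\to Z_i$. In particular $\dim T\leq\nu$. The line bundles $\pi_i^*L_i$ and $\pi_i^*(m_iL_i)$ are pulled back from $T_i$. So their limits are of the form $g^*L_T$ and $g^*D_T$, with $L_T$ ample.

Choose a closed point $z\in g(\pi^{-1}(F))$, the limit of points $z_i$. We check the hypotheses of Proposition \ref{p-AS} for $\mathcal{I}=g_*\MO_S(\up{-\Theta})$.

The fibre $g_i^{-1}(z_i)$ is connected, it meets $\pi_i^{-1}(F_i)$, and it maps into $B_i\cap\Phi_i$. So it maps into $F_i$. By Proposition \ref{p-main}(1), we have $\up{-\Theta}\geq0$ near $g^{-1}(z)$, and therefore $1\in\mathcal{I}_z$.

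Next choose $j\geq0$ such that $\mathcal{I}(D_T+jL_T)$ is globally generated. By Proposition \ref{p-main}(3), every section of $\pi_i^*(m_i+j)L_i+\up{-\Theta_i}$ is a regular section of $\pi_i^*(m_i+j)L_i$. The same is then true on the limit. Hence $\mathcal{I}\subset g_*\MO_S=\MO_T$, and hypothesis (1) holds. Hypothesis (2) is the ampleness assertion of Proposition \ref{p-main}(3) for the sequence $(m_i-b)L_i$.

We obtain a section of $g^*D_T+\up{-\Theta}$ which, as a section of $g^*D_T$, is regular and does not vanish on $g^{-1}(z)$. It is the limit of sections on the $S_i$ with the same property. By Proposition \ref{p-main}(3), there is a section of $m_iL_i$ on $X_i$ which does not vanish at some point of $F_i$. This section is pulled back from $Z_i$, so it does not vanish at $x_i$. This is a contradiction.
\end{proof}

\end{document}
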